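\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The Hardy operator in three variables]{The Hardy operator and the Stieltjes transform in three variables with two weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the pairs of weights for which the rectangular Hardy operator on $(0,\infty)^3$ is bounded between weighted $L^p$ spaces, $1<p<\infty$. No doubling, product or other side condition is imposed. The cases of one and two variables are due to Muckenhoupt (1972) and Sawyer (1985). Our criterion combines testing on rectangles with a new, second order testing condition, indexed by a split rectangle and one real parameter. As applications we characterize the weights for the Calder\'on operator, the Stieltjes transform and Hilbert's inequality in three variables. We also show that in four or more variables the problem contains the norm problem for an arbitrary non-negative matrix.
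\end{abstract}

\maketitle

\section{Introduction and results}

Let $\R^n_+=(0,\infty)^n$. Write $y\le x$ if $y_i\le x_i$ for every $i$, and let $\dn x=\{y:y\le x\}$ and $\up y=\{x:x\ge y\}$. The subject of this paper is the Hardy operator and its adjoint,
\[
Hf(x)=\int_{\dn x}f(y)\,dy,\qquad H^*g(y)=\int_{\up y}g(x)\,dx,
\]
together with the Stieltjes transform and the Calder\'on operator, given for $\lambda>0$ by
\[
S_\lambda f(x)=\int_{\R^n_+}\frac{f(y)\,dy}{\prod_i(x_i+y_i)^\lambda},\qquad
\mc C_\lambda f(x)=\int_{\R^n_+}\frac{f(y)\,dy}{\prod_i\max(x_i,y_i)^\lambda}.
\]
The operator $S_1$ is the square of the Laplace transform in $n$ variables. For $f\ge0$ we have $2^{-n\lambda}\mc C_\lambda f\le S_\lambda f\le\mc C_\lambda f$, and $\mc C_\lambda$ is a sum of $2^n$ operators of Hardy type. The weighted theory of all of them therefore rests on that of $H$.

By a weight we mean a non-negative, locally integrable function on $\R^n_+$, which we identify with the measure it defines. Given $1<p<\infty$ and weights $\sigma,w$, let $\mc N$ be the best constant in
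\begin{equation}\label{main-ineq}
\|H(f\sigma)\|_{L^p(w)}\le\mc N\|f\|_{L^p(\sigma)}.
\end{equation}
If $\sigma=v^{1-p'}$, then $\mc N$ is the norm of $H:L^p(v)\to L^p(w)$. Throughout, the constants implicit in $\lesssim$ and $\sim$ depend only on $p$.

\medskip

We first recall what is known. When $n=1$, Muckenhoupt \cite{M} proved that \eqref{main-ineq} holds exactly when $(H\sigma)^{1/p'}(H^*w)^{1/p}$ is bounded, and Andersen \cite{A} found the corresponding condition for $S_\lambda$. Duoandikoetxea, Mart\'in-Reyes and Ombrosi \cite{DMRO} studied the one-weight problem by means of a maximal operator. Cruz-Uribe, Dalmasso, Mart\'in-Reyes and Ortega Salvador \cite{CDMO} carried this over to variable exponents and to a radial Stieltjes transform on $\R^n$. In all these results the underlying sets are nested. The sets $\dn x$ are not nested when $n\ge2$, and the problem changes character. It was solved for $n=2$ by Sawyer \cite{S}.

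\begin{thm}[Sawyer]\label{sawyer}
If $n=2$ and $1<p<\infty$, then \eqref{main-ineq} holds if and only if $(H\sigma)^{1/p'}(H^*w)^{1/p}$ is bounded and, for all $z$,
\[
\int_{\dn z}(H\sigma)^p\,dw\le C\sigma(\dn z),\qquad
\int_{\up z}(H^*w)^{p'}\,d\sigma\le Cw(\up z).
\]
\end{thm}

Sawyer also treated $L^p\to L^q$ bounds with $p<q$, and Stepanov and Ushakova \cite{SU} showed that the first condition alone then suffices. The additional conditions thus belong to the case $p=q$, which is the one we study. For $n\ge3$, the characterizations in the literature require extra hypotheses, typically that one weight be a product of functions of one variable: see \cite{KMP,SU}. A product hypothesis also underlies the related Carleson embedding theorems on products of trees \cite{MPVZ,PP}, and these fail without it \cite{MPV}.

\medskip

Our goal is to characterize \eqref{main-ineq} for $n=3$ and arbitrary weights. We need two kinds of conditions. A rectangle will always be compact, with sides parallel to the axes.

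\begin{defn}\label{first}
Let $\mc A$ and $\mc A^*$ be the best constants such that for all rectangles $R\subset\R^3_+$,
\[
\int H(\chi_R\sigma)^p\,dw\le\mc A^p\sigma(R),\qquad
\int H^*(\chi_Rw)^{p'}\,d\sigma\le(\mc A^*)^{p'}w(R).
\]
\end{defn}

A \emph{split rectangle} is a rectangle $R\subset\R_+^3$ cut into a lower part $R^-$ and an upper part $R^+$ by a plane orthogonal to one of the three axes. We write the next formulas for the first axis, with the notation $\bar x=(x_2,x_3)$; for the other axes, permute the coordinates. Thus $R^-=[s,t]\times\Delta$ and $R^+=[t,s']\times\Delta$, where $\Delta$ is a rectangle in the plane. For $u\in\Delta$ let
\[
V(u)=w(\{x\in R^+:\bar x\ge u\}),\qquad
U(u)=\int_{\{y\in R^-:\,\bar y\le u\}}V(\bar y)^{p'-1}\,d\sigma(y).
\]
For $\tau>0$ let
\[
D_\tau=\big\{u\in\Delta:\ U(u')\le\tau\text{ and }V(u')\le\tfrac12V(u)\text{ for some }u'\in\Delta,\ u'\ge u\big\},
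\]
and define
\[
f_{R,\tau}(y)=V(\bar y)^{p'-1}\chi_{[s,t]\times D_\tau}(y).
\]
In words, we take the function on $R^-$ that is extremal for pairing against $\chi_{R^+}$, and cut it off shortly before its potential $U$ reaches the height $\tau$.

\begin{defn}\label{second}
Let $\mc B$ be the best constant such that for all split rectangles $R$ and all $\tau>0$,
\begin{equation}\label{B}
\int H(f_{R,\tau}\,\sigma)^p\,dw\le\mc B^p\,\tau\,w(R^+).
\end{equation}
Let $\mc B^*$ be the dual constant, obtained by reversing the order of $\R^3_+$ and exchanging $H$ with $H^*$, $\sigma$ with $w$, and $p$ with $p'$.
\end{defn}

Our main result is the following.

\begin{thm}\label{strong}
Given $1<p<\infty$ and weights $\sigma,w$ on $\R^3_+$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item The operator $f\mapsto H(f\sigma)$ is bounded from $L^p(\sigma)$ to $L^p(w)$.
\item The constants $\mc A$, $\mc A^*$, $\mc B$ and $\mc B^*$ are finite.
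\end{enumerate}
Moreover, $\mc N\sim\mc A+\mc A^*+\mc B+\mc B^*$.
\end{thm}

As in Theorem~\ref{sawyer}, each condition is the supremum of an explicit expression over finitely many real parameters. No arbitrary sets, capacities or auxiliary functions occur. As a step in the proof we identify the role of the first order conditions.

\begin{thm}\label{weak}
Given $1<p<\infty$ and weights $\sigma,w$ on $\R^3_+$, the norm of $f\mapsto H(f\sigma)$ from $L^p(\sigma)$ to $L^{p,\infty}(w)$ is comparable to $\mc A^*$.
\end{thm}

\begin{rem}\label{needed}
The terms $\mc B+\mc B^*$ in Theorem~\ref{strong} are not redundant. We check this with an example at the end of Section~\ref{last}.
\end{rem}

We now give the applications. For $J\subset\{1,2,3\}$, let $\le_J$ be the order on $\R^3_+$ with the coordinates in $J$ reversed, and let
\[
\sigma_J(y)=\sigma(y)\prod_{i\in J}y_i^{-\lambda p'},\qquad
w_J(x)=w(x)\prod_{i\notin J}x_i^{-\lambda p}.
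\]

\begin{thm}\label{stieltjes}
Given $1<p<\infty$, $\lambda>0$ and weights $\sigma,w$ on $\R^3_+$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item The operator $f\mapsto\mc C_\lambda(f\sigma)$ is bounded from $L^p(\sigma)$ to $L^p(w)$.
\item The operator $f\mapsto S_\lambda(f\sigma)$ is bounded from $L^p(\sigma)$ to $L^p(w)$.
\item Hilbert's inequality holds: for all $f,g\ge0$,
\[
\iint\frac{f(y)g(x)}{\prod_i(x_i+y_i)^\lambda}\,d\sigma(y)\,dw(x)\le C\|f\|_{L^p(\sigma)}\|g\|_{L^{p'}(w)}.
\]
\item For every $J$, the constants $\mc A,\mc A^*,\mc B,\mc B^*$ of the pair $(\sigma_J,w_J)$, taken with respect to $\le_J$, are finite.
\end{enumerate}
\end{thm}

Our last result explains why we stop at three variables. From the fourth on, $H$ can reproduce any positive kernel.

\begin{thm}\label{universal}
Let $n\ge4$ and let $K=(K_{ji})$ be a finite matrix with non-negative integer entries and no zero row. There exist weights $\sigma,w$ on $\R^n_+$, an integer $L$, and partitions $\{Y_i\}$ of $\{\sigma>0\}$ and $\{X_j\}$ of $\{w>0\}$, with $\sigma(Y_i)=w(X_j)=1$, such that
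\begin{equation}\label{intertwine}
H(\chi_{Y_i}\sigma)=K_{ji}/L\ \text{ on }X_j,\qquad
H^*(\chi_{X_j}w)=K_{ji}/L\ \text{ on }Y_i.
\end{equation}
Consequently, for all $1\le q\le p\le\infty$,
\[
\|H(\,\cdot\,\sigma)\|_{L^p(\sigma)\to L^q(w)}=L^{-1}\|K\|_{\ell^p\to\ell^q}.
\]
\end{thm}

A two-sided estimate of $\mc N$ for $n\ge4$ would therefore give, by scaling and approximation, one for the $\ell^p$ norm of every non-negative matrix.

The difference between three and four coordinates is familiar in combinatorial geometry. There, Zarankiewicz's problem for the relation $y\le x$ has a linear bound in $\R^3$ but not in $\R^4$ \cite{COZ,CH,C}. Lemma~\ref{majority} is a measure-theoretic relative of that linear bound; a similar use of two coordinates out of three appears in \cite{MPVZ}. The proof of Theorem~\ref{universal} refines Chazelle's configuration of points and rectangles \cite{C}. Lemma~\ref{upcrossing} is modeled on the upcrossing inequalities of Doob and Bishop \cite{B}.

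The proof of Theorem~\ref{strong} examines an extremal function $f$ for \eqref{main-ineq}. If $\mc A$ and $\mc A^*$ are small compared with $\mc N$, then $f$ takes many different sizes inside a typical set $\dn x$. After passing to the adjoint if necessary, this forces a fixed part of $\dn x$ to lie along a chain in two of the coordinates. The upcrossing inequality shows that along most short pieces of this chain, $f$ is comparable to a multiple of some $f_{R,\tau}$. A covering argument shows that these pieces capture a fixed part of the norm.

The paper is arranged as follows. Section~\ref{lemmas} contains the geometric lemmas. Theorem~\ref{weak} is proved in Section~\ref{secweak} and Theorem~\ref{strong} in Section~\ref{secstrong}. Theorems~\ref{stieltjes} and~\ref{universal} are proved in Section~\ref{last}.

\section{Technical results}\label{lemmas}

All measures in this section are finite and absolutely continuous. We will often use the elementary fact that for a measure $\mu$, a real measurable function $\phi$ and $s>0$,
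\begin{equation}\label{quantile}
\mu\big(\{y:\mu(\{\phi\le\phi(y)\})\le s\}\big)\le s.
\end{equation}
In particular, if $\mu$ lives on $\R^3$ and $F(x)=\mu(\dn x)$, then for $u\in\R^2$,
\begin{equation}\label{column}
\mu(\{z:\bar z\le u,\ F(z_1,u)\le s\})\le s.
\end{equation}

Let $y[i,x]$ be the point $y$ with its $i$th coordinate replaced by $x_i$. Write $y'\prec y$ if $y_i'\le y_i$ for at least two values of $i$. Any two points of $\R^3$ satisfy $y'\prec y$ or $y\prec y'$.

\begin{lem}\label{majority}
Let $\mu$ be a measure on $\R^3$ and $F(x)=\mu(\dn x)$. For all $x$ and $s>0$,
\[
\mu(\{y\le x:F(y[i,x])\le s\text{ for }i=1,2,3\})\le6s.
\]
\end{lem}

\begin{proof}
Call this set $B$. If $y'\le x$ and $y'\prec y$, then $y'\le y[i,x]$ for some $i$. Hence
\[
\mu(B)^2\le2\int_B\mu(\{y'\le x:y'\prec y\})\,d\mu(y)\le6s\,\mu(B).\qedhere
\]
\end{proof}

The next two lemmas concern quadrants in the plane. An arbitrary union of quadrants $\up b$ has a boundary of Lebesgue measure zero, and its interior is covered by countably many of them. To bound its measure it is therefore enough to consider finite subfamilies.

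\begin{lem}\label{cover}
Every finite family of pairs $a\le b$ of points in $\R^2$ has a subfamily whose intervals $[a_1,b_1]$ are pairwise disjoint and whose quadrants $\up a$ cover all the quadrants $\up b$ of the original family.
\end{lem}

\begin{proof}
Select a pair with $a_2$ minimal. Then $\up a$ contains every $b'$ with $b_1'\ge a_1$. The remaining pairs have $b_1'<a_1$; repeat the procedure with them.
\end{proof}

\begin{lem}\label{upcrossing}
Let $\alpha,\beta$ be measures on $\R^2$ and let $s>0$. Call $u$ \emph{low} if $\alpha(\up u)<s\beta(\up u)$, and \emph{high} if $\alpha(\up u)>128s\beta(\up u)$. Let $Z_j(s)$ be the set of $v$ for which there is a chain $u^1\le\dots\le u^{2j+1}\le v$, with $u^i$ high for odd $i$ and low for even $i$. Then
\[
\alpha(Z_j(s))\le2^{-j}\alpha(\R^2).
\]
\end{lem}

\begin{proof}
Let $A_i$ be the set of points lying above such an alternating chain of length $i$, so that $Z_j(s)=A_{2j+1}$. Let $i\ge3$ be odd. Then $A_i$ is a union of quadrants $\up b$, where $b$ is high and $b\ge a$ for some low $a$ with $\up a\subset A_{i-1}$. For such a pair,
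\[
128s\beta(\up b)<\alpha(\up b)\le\alpha(\up a)<s\beta(\up a).
\]
The set $\up a\setminus\up b$ is covered by the two half-strips $\{v\ge a:v_1<b_1\}$ and $\{v\ge a:v_2<b_2\}$. Hence one of them has $\beta$-measure at least $\beta(\up a)/4\ge\alpha(\up a)/(4s)$.

Apply Lemma~\ref{cover} to finitely many pairs for which the first half-strip has this property. The selected half-strips are disjoint subsets of $A_{i-1}$, so the union of the quadrants $\up b$ has $\alpha$-measure at most $4s\beta(A_{i-1})$. The other pairs are treated by exchanging the coordinates. Therefore $\alpha(A_i)\le8s\beta(A_{i-1})$.

The same argument with $\alpha$ and $\beta$ exchanged gives $\beta(A_{i-1})\le8(128s)^{-1}\alpha(A_{i-2})$. Thus $\alpha(A_i)\le\alpha(A_{i-2})/2$.
\end{proof}

Finally, we estimate the norm of the test functions.

\begin{lem}\label{testnorm}
For every split rectangle $R$ and $\tau>0$, we have $\int f_{R,\tau}^p\,d\sigma\le4\tau\,w(R^+)$.
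\end{lem}

\begin{proof}
Let $d\mu=V(\bar y)^{p'-1}\chi_{R^-}\,d\sigma$. Suppose $\bar y\in D_\tau$, and let $u'$ be as in the definition of $D_\tau$. The points $x\in R^+$ with $\bar x\ge\bar y$ and $\bar x\not\ge u'$ have $w$-measure at least $V(\bar y)/2$. For each of them, $(x_2,y_3)\le u'$ or $(y_2,x_3)\le u'$. By Fubini's theorem,
\[
\int f_{R,\tau}^p\,d\sigma\le2\int_{R^+}\mu\big(\{y:\bar y\le\bar x,\ \min(U(x_2,y_3),U(y_2,x_3))\le\tau\}\big)\,dw(x).
\]
By \eqref{quantile}, the integrand is at most $2\tau$.
\end{proof}

\section{Proof of Theorem \ref{weak}}\label{secweak}

By the duality of $L^{p',1}$ and $L^{p,\infty}$, the weak-type norm is comparable to the best constant $C$ such that
\begin{equation}\label{allsets}
\|H^*(\chi_Ew)\|_{L^{p'}(\sigma)}\le Cw(E)^{1/p'}\quad\text{for all measurable }E.
\end{equation}
In particular, it dominates a multiple of $\mc A^*$.

For the converse we may assume, by monotone convergence, that $\sigma$ and $w$ are supported in a rectangle $Q$. We will only test on rectangles contained in $Q$. Fix $f\ge0$ with $\|f\|_{L^p(\sigma)}=1$, and let $\mu=f\sigma$ and $F=H\mu$. Then $F$ is continuous, and $\Lambda^p=\sup_{t>0}t^pw(\{F>t\})$ is finite. Fix $t>0$ and define
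\[
\Gamma_i(z)=\{x\ge z:F(z[i,x])\ge t/12\},\qquad
B(z)=\{y:z\prec y,\ F(y\vee z)\le t\},
\]
where $y\vee z$ is the coordinatewise maximum. Each set $\Gamma_i(z)\cap Q$ is empty or a rectangle. By \eqref{column} and Fubini's theorem,
\begin{equation}\label{twobounds}
\int\chi_{B(z)}(y)\,d\mu(z)\le3t,\qquad
\int w(\Gamma_i(z))\,d\mu(z)\le\int_{\{F\ge t/12\}}F\,dw\lesssim\Lambda^pt^{1-p}.
\end{equation}

If $F(x)>t$, choose $x'\le x$ with $F(x')=t$. By Lemma~\ref{majority}, the set of $z\le x'$ with $x'\in\bigcup_i\Gamma_i(z)$ has $\mu$-measure at least $t/2$. Any two points $y,z$ of this set satisfy $y\in B(z)$ or $z\in B(y)$. Hence
\[
\frac{t^2}8\le\sum_i\int\chi_{\Gamma_i(z)}(x)\,\mu(B(z)\cap\dn x)\,d\mu(z).
\]
Integrate with respect to $w$, and use H\"older's inequality twice together with \eqref{twobounds}:
\begin{align*}
t^2w(\{F>t\})&\lesssim\sum_i\int\!\!\int_{B(z)}H^*(\chi_{\Gamma_i(z)}w)\,f\,d\sigma\,d\mu(z)\\
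&\le\mc A^*\sum_i\int\|f\chi_{B(z)}\|_{L^p(\sigma)}\,w(\Gamma_i(z))^{1/p'}\,d\mu(z)\\
&\lesssim\mc A^*t^{1/p}(\Lambda^pt^{1-p})^{1/p'}=\mc A^*\Lambda^{p-1}t^{2-p}.
\end{align*}
Multiplying by $t^{p-2}$ and taking the supremum gives $\Lambda\lesssim\mc A^*$.\qed

\section{Proof of Theorem \ref{strong}}\label{secstrong}

Clearly $\mc A,\mc A^*\le\mc N$. Lemma~\ref{testnorm} and its dual give $\mc B,\mc B^*\le4\mc N$.

For the converse we may again suppose that $\sigma$ and $w$ are supported in a rectangle $Q$. Indeed, we will only use rectangles and split rectangles contained in $Q$, and for these the testing inequalities survive the truncation of the weights. All points of $\R^3$ below lie in $Q$. Now $\mc N$ is finite, and we may assume that it is positive. Multiplying $w$ by $c$ multiplies all five constants by $c^{1/p}$, so we normalize $\mc N=1$.

It suffices to find $\delta=\delta(p)>0$ such that
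\[
\mc A+\mc A^*\le\delta\quad\text{implies}\quad\mc B\gtrsim1.
\]
Assume $\mc A+\mc A^*\le\delta$. We write $o(1)$ for a quantity that tends to $0$ with $\delta$, at a rate depending only on $p$.

\subsection*{Step 1: the extremal function}
If $f_n\to f$ weakly in $L^p(\sigma)$, then $H(f_n\sigma)\to H(f\sigma)$ pointwise and boundedly. Hence the norm is attained at some $f\ge0$ with $\|f\|_{L^p(\sigma)}=1$. Let
\[
\mu=f\sigma,\qquad F=H\mu,\qquad\nu=F^{p-1}w,\qquad G=H^*\nu.
\]
Then $\int Gf\,d\sigma=1$ and $\|G\|_{L^{p'}(\sigma)}\le1$. By the case of equality in H\"older's inequality,
\begin{equation}\label{euler}
\mu=G^{p'-1}\sigma,\qquad\nu=F^{p-1}w,\qquad\int G\,d\mu=\int F\,d\nu=1.
\end{equation}
These relations are invariant under the duality described in Definition~\ref{second}.

We define four random points. The pair $(y,x)$ has law $\chi_{\{y\le x\}}\,d\mu(y)\,d\nu(x)$. Given this pair, $\xi$ and $z$ are independent, with laws
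\[
\chi_{\up y}(\xi)\,\frac{d\nu(\xi)}{G(y)}\qquad\text{and}\qquad\chi_{\dn x}(z)\,\frac{d\mu(z)}{F(x)}.
\]
Given $y$, the points $x$ and $\xi$ are independent and have the same law. Given $x$, the same is true of $y$ and $z$.

For $k,l\in\mathbb Z$ let $X_k=\{2^k<F\le2^{k+1}\}$, $Y_l=\{2^l<G\le2^{l+1}\}$, and
\[
\theta_k(y)=\frac{\nu(X_k\cap\up y)}{G(y)},\qquad
\theta^*_l(x)=\frac{\mu(Y_l\cap\dn x)}{F(x)}.
\]
Note that $\sum_k\theta_k(y)=1$. When they are not indices of summation, $k$ and $l$ are determined by $x\in X_k$ and $y\in Y_l$, and we write $\theta=\theta_k(y)$ and $\theta^*=\theta_l^*(x)$. Both are positive almost surely.

\subsection*{Step 2: the levels are spread out}
By Theorem~\ref{weak}, \eqref{allsets} holds with $C\lesssim\delta$. Hence by \eqref{euler},
\[
\E\sum_k\theta_k(y)^{p'}=\sum_k\int H^*(\chi_{X_k}\nu)^{p'}\,d\sigma
\lesssim\delta^{p'}\sum_k2^{kp}w(X_k)\le\delta^{p'}.
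\]
Thus $\vartheta(y)=\sup_k\theta_k(y)$ has mean $o(1)$.

Suppose that $\theta F(x)<F(\xi)\le F(x)$ and $\xi\in X_i$. Then $x\in X_{i+d}$ for some $d\ge0$, and $\theta_{i+d}(y)<2^{1-d}$. Given $y$, the probability of this is at most
\[
\sum_i\theta_i(y)\sum_{d\ge0}\min(\vartheta(y),2^{1-d})\lesssim\vartheta(y)^{1/2}.
\]
Therefore
\begin{equation}\label{separated}
\mathbb P\big(\theta F(x)<F(\xi)\le F(x)\big)=o(1).
\end{equation}
By the symmetry between $x$ and $\xi$, the ratio of the smaller of $F(x),F(\xi)$ to the larger has mean $o(1)$. This ratio dominates $F(y)^2/(F(x)F(\xi))$. Conditional independence and the Cauchy--Schwarz inequality now give the first of the estimates
\begin{equation}\label{deep}
\E\,\frac{F(y)}{F(x)}=o(1),\qquad
\mathbb P(\xi\le x)=\E\,\frac{G(\xi)}{G(y)}=o(1).
\end{equation}
The second is its dual.

\subsection*{Step 3: an event of definite probability}
By duality we may assume that $\mathbb P(\theta^*\le\theta)\ge1/2$. By Lemma~\ref{majority}, with probability at least $3/4$ we have $F(y[i,x])>F(x)/24$ for some $i$. After permuting the coordinates, we thus have $\theta^*\le\theta$ and $F(x_1,\bar y)>F(x)/24$ with probability at least $1/12$. Let $a=1/50$ and
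\[
T(y,x)=\{y':y_1<y_1'\le x_1,\ \bar y'\le\bar y\}.
\]
Then $\mu(T(y,x))=F(x_1,\bar y)-F(y)$. By \eqref{deep}, for small $\delta$ the set $\mc E$ of pairs $(y,x)$ with $\theta^*\le\theta$ and $\mu(T(y,x))\ge2aF(x)$ has probability at least $1/13$.

With probability at least $13^{-2}/2$, both $(y,x)$ and $(y,\xi)$ lie in $\mc E$ and $F(\xi)\le F(x)$. By Step 2, at the cost of $o(1)$ we may also require that $F(\xi)\le\theta F(x)$, $\theta<a$ and $\xi\not\le x$. Then $F(\xi)<F(x_1,\bar y)$, and so $\xi_1<x_1$. Hence $\xi_2>x_2$ or $\xi_3>x_3$. Exchanging the last two coordinates if necessary, we assume that the first alternative is at least as likely. Finally, by \eqref{column}, the points $z\in T(y,x)$ with $F(z_1,\bar y)\ge aF(x)$ have conditional probability at least $a$.

We conclude that there is an absolute constant $c_0>0$ such that, with probability at least $c_0$,
\begin{gather}
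\theta^*\le\theta,\qquad z\in T(y,x),\qquad F(z_1,\bar y)\ge aF(x),\label{cz}\\
F(\xi)\le\theta F(x),\qquad\mu(T(y,\xi))\ge aF(\xi),\qquad\xi_1\le x_1,\qquad\xi_2\ge x_2.\label{cxi}
\end{gather}

For given $z$ and $k$, define functions on the plane by
\[
W(u)=2^{k(p-1)}w(\up(z_1,u)),\qquad\rho(u)=\frac{W(u)}{G(z_1,u)}.
\]
For a small $\eps\in(0,1)$ we impose three more conditions:
\begin{gather}
G(z_1,\bar y)\ge\eps G(y),\label{c1}\\
W(\bar y)\le\eps^{-1}\theta G(y),\label{c2}\\
\min\big(W(x_2,y_3),W(y_2,x_3)\big)\ge\eps\theta G(y).\label{c3}
\end{gather}
We claim that the probability that \eqref{cz} holds and one of these fails is $\lesssim\eps$.

For \eqref{c1} this follows from $G(z_1,\bar y)\ge G(x_1,\bar y)$ and \eqref{quantile}.

For \eqref{c2}, let $h_k(y)=2^{k(p-1)}w(\up y\cap\{F\ge a2^k\})$. Summing a geometric series, we get
\begin{equation}\label{hk}
\sum_kh_k(y)\lesssim G(y).
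\end{equation}
Under \eqref{cz} we have $W(\bar y)\le h_k(y)$. So if \eqref{c2} fails, then $\theta_k(y)<\eps h_k(y)/G(y)$. Given $y$, these values of $k$ have total probability $\lesssim\eps$.

For \eqref{c3}, fix $y$, $z$ and $k$. By \eqref{quantile}, the points $x\ge(z_1,\bar y)$ that violate it have $w$-measure at most $2\eps2^{-k(p-1)}\theta_k(y)G(y)$. Those in $X_k$ therefore have $\nu$-measure $\lesssim\eps\theta_k(y)G(y)$. Under \eqref{cz} we have $\bar z\le\bar y$ and $F(z_1,\bar y)\le2^{k+1}$, so by \eqref{column} the relevant points $z$ have $\mu$-measure at most $2^{k+1}$. Since $F(x)>2^k$, the probability is $\lesssim\eps\int\sum_k\theta_kG\,d\mu=\eps$. This proves the claim.

Fix $\eps=\eps(p)$ so that \eqref{cz}--\eqref{c3} hold with probability at least $c_0/2$. Define the integers $j=j_k(y)$ and $m$ by
\[
2^{-j-1}<\theta_k(y)\le2^{-j},\qquad m=l-j.
\]
Then $2^{m-1}<\theta G(y)\le2^{m+1}$. Let $M=256\eps^{-2}$ and fix an integer $L$ with $2^L>8\eps^{-2}$. For some residue $m_0$, the conditions \eqref{cz}--\eqref{c3} and $m\equiv m_0\pmod L$ hold with probability at least $4c_1$, where $c_1=c_0/(8L)$.

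We remove one more exceptional set. Given $z$ and $k$, let $\alpha$ and $\beta$ be the projections onto the last two coordinates of the measures
\[
2^{k(p-1)}\chi_{\up z\cap\{F\ge a2^k\}}\,w\qquad\text{and}\qquad\chi_{\up z}\,\nu.
\]
In the notation of Lemma~\ref{upcrossing}, put
\[
Z=\bigcup_{j\ge j_0}\big(Z_j(2^{-j}/M)\cup Z_j(2^{-j}M/128)\big).
\]
The total mass of $\alpha$ is $h_k(z)$, and $(z,x)$ has the same law as $(y,x)$. By Lemma~\ref{upcrossing} and \eqref{hk},
\[
\mathbb P(\bar x\in Z)\lesssim2^{-j_0}\int\sum_kh_k(z)\,d\mu(z)\lesssim2^{-j_0}.
\]
Let $\ell_j=2^{-j/2}$. Fix $j_0=j_0(p)$ so large that this probability is at most $c_1$ and
\begin{equation}\label{j0}
\sum_{j\ge j_0}(12j+5)\ell_j\le c_1/3.
\end{equation}
By Step 2 we can now fix $\delta$ so that also $\mathbb P(j<j_0)\le c_1$. Let $\Omega$ be the event that \eqref{cz}--\eqref{c3} hold, $m\equiv m_0$, $j\ge j_0$ and $\bar x\notin Z$. Then
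\begin{equation}\label{Omega}
\mathbb P(\Omega)\ge2c_1.
\end{equation}

\subsection*{Step 4: cutting $\dn x$ into pieces}
In this step we fix $x$ and $z$, and hence $k$, with $\bar x\notin Z$. Let $S$ be the set of $y\le x$ that satisfy \eqref{cz}, \eqref{c1}--\eqref{c3}, $m(y)\equiv m_0$ and $j(y)\ge j_0$. It has the following three properties.

\begin{enumerate}[label=(\alph*)]
\item If $y,y'\in S$ and $m(y')<m(y)$, then $y_2<y_2'$, $y_3<y_3'$ and $W(\bar y')\le W(\bar y)/2$.
\item The points of $S$ with given values of $j$ and $m$ have $\mu$-measure at most $2^{-j}F(x)$.
\item If $y\in S$ and $j=j(y)$, then $128\cdot2^{-j}/M<\rho(\bar y)<2^{-j}M/128$. Moreover, $\alpha(\up u)=W(u)$ and $\beta(\up u)=G(z_1,u)$ for all $u\ge\bar y$.
\end{enumerate}

To see (a), note that $m(y')\le m(y)-L$. By \eqref{c2} and \eqref{c3},
\[
W(\bar y')\le\eps^{-1}2^{m(y)-L+1}<\tfrac12\min\big(W(x_2,y_3),W(y_2,x_3)\big)\le\tfrac12W(\bar y).
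\]
As $W$ is decreasing, $\bar y'$ lies below neither $(x_2,y_3)$ nor $(y_2,x_3)$. Since $\bar y'\le\bar x$, (a) follows. In (b), the points in question lie in a single set $Y_l$, and $\theta^*\le\theta\le2^{-j}$. The first part of (c) follows from \eqref{c1}--\eqref{c3} and $G(z_1,\bar y)\le G(y)$, and the second from \eqref{cz}.

Fix $j\ge j_0$. Go through the sets in (b) in order of decreasing $m$, and join consecutive sets into a \emph{piece}, closing the piece as soon as its measure reaches $\ell_jF(x)$. We obtain pieces $P_1,\dots,P_N$ of \emph{index} $j$, with
\[
\ell_jF(x)\le\mu(P_b)\le2\ell_jF(x),
\]
and a remainder of measure at most $\ell_jF(x)$. For $1<b<N$ let
\[
\Pi(P_b)=\{u:\bar r\le u\le\bar r'\text{ for some }r\in P_{b-1},\ r'\in P_{b+1}\}.
\]
Call such a piece \emph{regular} if $2^{-j}/M\le\rho\le2^{-j}M$ on all of $\Pi(P_b)$.

At most $6j$ of the pieces with $1<b<N$ are not regular. Otherwise $j+1$ of them would violate the same one of the two bounds and have subscripts congruent modulo $3$. By (a), the offending points $u$, together with their points $\bar r,\bar r'$, would form a chain below $\bar x$. By (c), this chain would put $\bar x$ in $Z$. In view of \eqref{j0}, the regular pieces of all indices cover $S$ up to a set of measure at most $c_1F(x)/3$.

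Let $I(P)$ be the smallest interval containing $\{y_3:y\in P\}$. We claim that, as $P$ runs over all regular pieces,
\begin{equation}\label{overlap}
\sum_P\chi_{\Pi(P)}\lesssim1,\qquad\sum_P\chi_{I(P)}\lesssim1.
\end{equation}
By (a), a point $u$ lies in at most three sets $\Pi(P)$ of a given index, and $\rho(u)$ determines the index up to a bounded error. This gives the first bound. Also by (a), the intervals $I(P)$ of a given index are disjoint. If $I(P)$ meets $I(P')$, then the intervals $[\min_Pm,\max_Pm]$ and $[\min_{P'}m,\max_{P'}m]$ meet. So one of the two pieces, say $P'$, contains a point $y'$ with $\min_Pm\le m(y')\le\max_Pm$. Then $\bar y'\in\Pi(P)$ by (a), and by (c) the two indices differ by a bounded amount. This proves \eqref{overlap}.

Call a regular piece $P$ of index $j$ \emph{good} if
\begin{equation}\label{good}
\mu(\{y'\le x:\bar y'\in\Pi(P)\})\le K\ell_jF(x).
\end{equation}
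By \eqref{overlap}, the other regular pieces have total measure $\lesssim F(x)/K$. Fix $K=K(p)$ so that this is at most $c_1F(x)/3$.

Next we show that a piece usually fills a fixed part of $\dn\xi$. Let $\eta>0$. Given a good piece $P$, let $P^\flat$ be the set of $y\in P$ for which there is a point $\xi\ge y$ that satisfies \eqref{cxi} and
\[
\mu(P\cap\dn\xi)<\eta F(\xi).
\]
Take finitely many such pairs $(y,\xi)$, and apply Lemma~\ref{cover} to the pairs $-(\xi_1,\xi_3)\le-(y_1,y_3)$. Denote the selected ones by $(y^i,\xi^i)$. The sets $T(y^i,\xi^i)$ are disjoint subsets of $\dn x$. Since $\xi_2^i\ge x_2$, the sets $\dn\xi^i$ cover every $y'\in P$ such that $(y_1',y_3')\le(y_1,y_3)$ for one of the given points $y$.

Let $(y^*,\xi^*)$ be the selected pair with $\xi_1^*$ largest. A point $y'$ of $\bigcup_iT(y^i,\xi^i)$ with $y_3'\le y_3^*$ lies below $\xi^*$, and every other point of this union has $y'_3\in I(P)$. Moreover, $F(\xi^*)\le2^{-j}F(x)\le\mu(P)$. Hence
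\[
\sum_i\mu(P\cap\dn\xi^i)\le\frac\eta a\sum_i\mu(T(y^i,\xi^i))
\le\frac\eta a\Big(\mu(P)+\mu(\{y'\le x:y_3'\in I(P)\})\Big).
\]
By the observation preceding Lemma~\ref{cover}, the right-hand side also bounds the outer measure of $P^\flat$. By \eqref{overlap}, its sum over all good pieces is $\lesssim\eta F(x)$. Fix $\eta=\eta(p)$ so that this sum is at most $c_1F(x)/3$.

We have shown that every $y\in S$ outside a set of $\mu$-measure at most $c_1F(x)$ lies in a good piece $P$ such that
\begin{equation}\label{dense}
\mu(P\cap\dn\xi)\ge\eta F(\xi)\quad\text{for all }\xi\ge y\text{ that satisfy \eqref{cxi}}.
\end{equation}

\subsection*{Step 5: the test functions}
We now define test functions that do not depend on $x$. Call a triple $(r,z,k)$ \emph{admissible} if $\theta_k(r)>0$ and, with $j=j_k(r)$,
\[
\bar z\le\bar r,\qquad F(z_1,\bar r)\le2^{k+1},\qquad W(\bar r)\le\eps^{-1}2^{-j}G(r).
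\]
To such a triple associate the rectangle $R=\{y\in Q:\bar y\ge\bar r\}$, split by the plane $y_1=z_1$, and the number
\[
\tau=2K(2^{-j}M)^{p'-1}\ell_j.
\]
For this split rectangle, $V=2^{-k(p-1)}W$ and $w(R^+)=V(\bar r)$. Let
\[
E=E(r,z,k)=\{y\in R^-:\bar y\in D_\tau,\ j_k(y)=j,\ W(\bar y)\ge\eps2^{-j-1}G(y)\}.
\]
By \eqref{euler}, $f_{R,\tau}\,\sigma\gtrsim2^{-k}2^{-j(p'-1)}\chi_E\,\mu$. Also, $\tau w(R^+)\lesssim2^{-jp'}2^{-k(p-1)}\ell_jG(r)$. Therefore \eqref{B} gives
\begin{equation}\label{tested}
\int\mu(E\cap\dn\xi)^p\,dw(\xi)\lesssim\mc B^p\,2^k\ell_j\,G(r).
\end{equation}

Define the random variable
\[
\Phi=\frac1{2^k\ell_j}\,\mu\big(\{r:(r,z,k)\text{ is admissible},\ y\in E,\ \mu(E\cap\dn\xi)\ge\eta F(\xi)\}\big),
\]
where $j=j_k(y)$ and $E=E(r,z,k)$. We will bound its mean from below and from above.

Let $x,z$ be as in Step 4, let $P=P_b$ be a good piece of index $j$, and let $r\in P_{b-1}$. Since $r\in S$, the triple $(r,z,k)$ is admissible. We claim that $P\subset E(r,z,k)$. Fix $r'\in P_{b+1}$. If $y'\in R^-$ and $\bar y'\le\bar r'$, then $y'\le x$ and $\bar y'\in\Pi(P)$. As $P$ is regular,
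\[
W(\bar y')\le2^{-j}MG(z_1,\bar y')\le2^{-j}MG(y').
\]
By \eqref{euler} and \eqref{good},
\[
U(\bar r')\le2^{-k}(2^{-j}M)^{p'-1}K\ell_jF(x)\le\tau.
\]
If $y\in P$, then $y_1\le z_1$ by \eqref{cz}. By (a), $\bar r\le\bar y\le\bar r'$ and $V(\bar r')\le V(\bar y)/2$. Hence $y\in R^-$ and $\bar y\in D_\tau$. Together with \eqref{c3}, this proves the claim.

Since $\mu(P_{b-1})\ge2^k\ell_j$, it follows from \eqref{dense} that $\Phi\ge1$ on $\Omega$, unless $y$ lies in the exceptional set of Step 4. Given $x$ and $z$, that set has probability at most $c_1$. By \eqref{Omega} and Fubini's theorem, applied to the event $\Omega\cap\{\Phi<1\}$, we get $\E\Phi\ge c_1$.

On the other hand, $\Phi$ depends on $x$ only through $k$, and
\[
\frac1{G(y)}\int_{X_k\cap\up y}\frac{d\nu(x)}{F(x)}\le2^{-k}\theta_k(y)\le2^{-k-j}.
\]
We integrate first in $x$ and then in $y$, recalling that $j_k(y)=j_k(r)$ on $E$ and that $\nu=F^{p-1}w$. With the outer integrals taken over admissible triples, and with $j=j_k(r)$, we obtain
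\begin{align*}
\E\Phi&\le\sum_k\iint\frac{2^{-2k-j}}{\ell_j}\int_{\{\mu(E\cap\dn\xi)\ge\eta F(\xi)\}}\mu(E\cap\dn\xi)\,d\nu(\xi)\,d\mu(z)\,d\mu(r)\\
&\le\eta^{1-p}\sum_k\iint\frac{2^{-2k-j}}{\ell_j}\int\mu(E\cap\dn\xi)^p\,dw(\xi)\,d\mu(z)\,d\mu(r)\\
&\lesssim\mc B^p\sum_k\iint2^{-k}\theta_k(r)G(r)\,d\mu(z)\,d\mu(r),
\end{align*}
where the last line uses \eqref{tested}. For given $r$ and $k$, the admissible points $z$ have $\mu$-measure at most $2^{k+1}$, by \eqref{column}. Thus
\[
c_1\le\E\Phi\lesssim\mc B^p\int\sum_k\theta_k(r)G(r)\,d\mu(r)=\mc B^p.
\]
Hence $\mc B\gtrsim1$, as required.\qed

\section{Proofs of Theorems \ref{stieltjes} and \ref{universal}}\label{last}

\begin{proof}[Proof of Theorem \ref{stieltjes}]
Statements (i) and (ii) are equivalent because the kernels are comparable, and (iii) is the dual form of (ii). Let $H_J$ be the Hardy operator for the order $\le_J$, and put $a_J(x)=\prod_{i\notin J}x_i^{-\lambda}$ and $b_J(y)=\prod_{i\in J}y_i^{-\lambda}$. Then
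\[
\mc C_\lambda(f\sigma)=\sum_Ja_JH_J(b_Jf\sigma).
\]
By positivity, (i) holds if and only if each term is bounded. The substitution $f=b_J^{p'-1}g$ turns the bound for the $J$th term into \eqref{main-ineq} for $H_J$ and the pair $(\sigma_J,w_J)$. The proof of Theorem~\ref{strong} takes place in a fixed rectangle, which we may reflect in the coordinates belonging to $J$. It therefore applies to $H_J$, and (i) is equivalent to (iv).
\end{proof}

The two remaining constructions use finite sets $X,Y\subset\R^n$ that carry masses $w(x)$ and $\sigma(y)$. To obtain weights, spread these masses uniformly over the cubes $x+(0,\gamma)^n$ and $y-(0,\gamma)^n$, and translate into $\R^n_+$. For small $\gamma$, the cube of $y$ lies entirely below that of $x$ if $y\le x$. Otherwise none of its points lies below a point of that cube. The operator norms are thus unchanged.

\begin{proof}[Proof of Theorem \ref{universal}]
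Say that a matrix \emph{covers} $K$ if it arises by replacing each entry $K_{ji}$ with a non-negative $L\times L$ block whose row and column sums all equal $K_{ji}$. A cover of a cover is a cover. It is enough to find finite sets $X,Y\subset\R^4$ for which the matrix of the relation $y\le x$ covers $K$. Giving every point the mass $1/L$ then yields \eqref{intertwine}; for $n>4$ we append constant coordinates. Using circulant blocks, we may first assume that the entries of $K$ are $0$ and $1$.

Let $K$ have $m$ rows and $N$ columns. Let $G_0=\mathbb Z_2^N$, with basis $e_1,\dots,e_N$, and for $1\le j\le m$ let $G_j$ be the span of $\{e_i:K_{ji}=1\}$. On $\mc G=G_0\times\dots\times G_m$ define $s(g)=g_0+\dots+g_m$. A \emph{$j$-line} is a subset of $\mc G$ obtained by fixing every coordinate except $g_j$. Let $Y_i=s^{-1}(e_i)$, and let $X_j$ be the set of $j$-lines that meet $s^{-1}(0)$.

The map $s$ sends each $j$-line bijectively onto a coset of $G_j$, and this coset is $G_j$ itself exactly for the lines in $X_j$. Hence all the sets $X_j$ and $Y_i$ have $|s^{-1}(0)|$ elements. Each line of $X_j$ contains $K_{ji}$ points of $Y_i$, and each point of $Y_i$ lies on $K_{ji}$ lines of $X_j$. So the incidence matrix covers $K$.

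Let $\phi(g)$ and $\psi(g)$ be the ranks of $g$ in the lexicographic orders that read its coordinates from the left and from the right. Fixing $g_0,\dots,g_{j-1}$ means requiring $\phi$ to lie in an interval $[a,b]$. Fixing $g_{j+1},\dots,g_m$ means requiring $\psi$ to lie in an interval $[c,d]$. Thus $g$ lies on the corresponding line if and only if
\[
(\phi(g),-\phi(g),\psi(g),-\psi(g))\le(b,-a,d,-c).
\]
This gives the required sets in $\R^4$.

By \eqref{intertwine} and Schur's test, the block of $H(\,\cdot\,\sigma)$ from $Y_i$ to $X_j$ has norm at most $K_{ji}/L$ on $L^p$. Since $w(X_j)=1$ and $q\le p$,
\[
\|H(f\sigma)\|_{L^q(X_j,w)}\le L^{-1}\sum_iK_{ji}\|f\|_{L^p(Y_i,\sigma)}.
\]
Equality holds when $f\ge0$ is constant on each $Y_i$. The identity for the norms follows.
\end{proof}

\begin{proof}[Proof of Remark \ref{needed}]
Let $N=2^d$. Let $Y$ be the set of binary words $y$ of length $1\le|y|\le N$. Let $X$ be the set of pairs $(I,\omega)$, where $I$ is a dyadic block of $\{1,\dots,N\}$ and $\omega$ is a word of length $\max I$. Denote by $[a_y,b_y]\subset[0,1]$ the dyadic interval coded by $y$. Place $y$ at $(a_y,-b_y,-|y|)$ and $(I,\omega)$ at $(a_\omega,-b_\omega,-\min I)$. Then $y\le(I,\omega)$ exactly when $y$ is a prefix of $\omega$ and $|y|\in I$. Let
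\[
\sigma(y)=2^{|y|(p'-1)},\qquad w(I,\omega)=|I|^{1-p}2^{-|\omega|}.
\]
For $f=1/\sigma$ we have $\int f^p\,d\sigma=N$ and $\int H(f\sigma)^p\,dw=\sum_I|I|=(d+1)N$. Hence $\mc N^p\ge d+1$.

The masses $\sigma(y)$ below any point of $X$ form a geometric sequence, and $w(\up y)\lesssim2^{-|y|}=\sigma(y)^{1-p}$. So for $E\subset Y$,
\[
\int H(\chi_E\sigma)^p\,dw\lesssim\sum_{y\in E}\sigma(y)^pw(\up y)\lesssim\sigma(E).
\]
For $E\subset X$, choose a uniformly random word of length $N$. Let $\chi_I$ be the indicator of the event that $I$, paired with the prefix of length $\max I$, belongs to $E$. By Jensen's inequality and another geometric sum,
\[
\int H^*(\chi_Ew)^{p'}\,d\sigma\le\sum_{i=1}^N\E\Big(\sum_{I\ni i}|I|^{1-p}\chi_I\Big)^{p'}
\lesssim\sum_{i=1}^N\E\sum_{I\ni i}|I|^{-p}\chi_I=w(E).
\]
By convexity, both bounds remain true for arbitrary measurable sets after the masses are spread over cubes. Thus $\mc A+\mc A^*\lesssim1$, while $\mc N\to\infty$ as $d\to\infty$.
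\end{proof}

\end{document}
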